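\documentclass[11pt,a4paper]{article}
\usepackage[width=15.92cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\mean}[2]{\langle #1\rangle_{#2}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{Convergence of Centroid Collocation for First-Kind Boundary Integral Equations on Unstructured Surface Meshes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The simplest boundary element method in three dimensions approximates a single-layer density by piecewise constants and imposes the integral equation at the centroids of the panels. Its convergence on unstructured meshes is a long-standing open problem, because point evaluation is not a compact perturbation of the Galerkin method. By periodizing a Green's function separately for each panel, we obtain a G\r{a}rding inequality from a condition on the shape of one panel alone. For the Laplace and Helmholtz equations, this yields stability and convergence of optimal order on every smooth closed surface and for all triangulations with angles of at least $30^\circ$, however strongly they are graded. We also treat planar screens, and rectangular panels on axis-parallel polyhedra such as the cube. Some restriction of the panel shape is unavoidable: every polyhedral surface has a triangulation on whose uniform refinements the method fails.
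\end{abstract}

\section{Introduction}

Capacitances of conductors, potential flows, and waves scattered by sound-soft bodies can all be computed from an integral equation on a surface $\Gamma\subset\R^3$,
\begin{equation}\label{eq:bie}
 (V_k\varphi)(x):=\int_\Gamma\frac{e^{\ii k|x-y|}}{4\pi|x-y|}\,\varphi(y)\dd s(y)=f(x),\qquad x\in\Gamma,
\end{equation}
with wave number $k\ge0$. The most elementary way to solve it is to cut $\Gamma$ into panels, to take the density constant on each panel, and to require~\eqref{eq:bie} at the centroids. Maxwell computed the capacitance of a square plate in this way~\cite{Max}. The scheme is a model example of the method of moments~\cite{Har} and underlies capacitance solvers such as FastCap~\cite{NW}. The purpose of this paper is to decide whether it converges on unstructured meshes.

One could avoid the question by using the Galerkin method, whose theory is complete~\cite{SS}. However, a Galerkin matrix entry is a singular integral over two panels, whereas a collocation entry is an integral over one panel and, for flat panels and $k=0$, an elementary function. Collocation therefore remains in wide use.

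On curves, spline collocation is well understood through the work of Arnold, Saranen and Wendland~\cite{AW,SW}. On surfaces, the stability results for equations of the first kind that are known to us rely on a translation-invariant grid. Costabel and McLean~\cite{CM} treat tensor-product splines on the torus. Dahmen, Pr\"o\ss dorf and Schneider~\cite{DPS} treat general shift-invariant spaces in the periodic setting, and Costabel, Penzel and Schneider~\cite{CPS} a uniform grid on a rectangular screen. Already the sphere carries no such grid. Stability on general surfaces is recorded as an open problem in, e.g.,~\cite{Atk,RS}. The obstacle is that, on densities oscillating at the scale of the mesh, the difference between the collocation and the Galerkin form has the same order as the forms themselves.

We prove that the method is stable and converges with optimal order in $H^{-1/2}(\Gamma)$ on all smooth closed surfaces, provided that the triangles have angles of at least $30^\circ$ (Theorem~\ref{th:conv}). This is the angle bound delivered by Chew's mesh generator~\cite{Chew}. Nothing is assumed about the connectivity of the mesh or about the relative size of the panels. The theorem also covers planar screens and axis-parallel polyhedra. In the other direction, we show that the usual hypotheses of shape regularity and quasi-uniformity do not imply convergence (Theorem~\ref{th:div}). We do not claim that $30^\circ$ is the critical angle, and our positive results do not cover polyhedra with oblique edges.

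The passage from a G\r{a}rding inequality to convergence is as in the analysis of a strongly singular volume integral equation by Lechleiter and Nguyen~\cite{LN}, which builds on~\cite{Vai}. They also face an operator that is not compact. They replace its kernel by a periodic one, which has the same singularity and is diagonalized by trigonometric functions. They then prove a G\r{a}rding inequality by splitting an energy integral over subdomains, and conclude by Fredholm theory. In~\cite{LN} the periodization is done once, around the whole scatterer. Our periodic Green's function arises by reflection, separately for each panel, so that the mesh itself needs no periodic structure. Two further tools are classical: smearing point charges over spheres goes back to Onsager~\cite{Ons}, and element bubbles are standard in a posteriori estimates~\cite{Ver}. The idea of detecting instability through a lattice symbol appears in~\cite{CM} and, for a volume discretization, in~\cite{CDN}.

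The paper proceeds as follows. Section~\ref{se:setting} describes the meshes and collects known facts on $V_k$. In Section~\ref{se:panel} we periodize on a single panel and prove the key inequality. Section~\ref{se:discrete} derives the G\r{a}rding inequality and the error estimates, and Section~\ref{se:example} contains the example of divergence.

\emph{Notation:} The mean of $u$ over a curve or surface $S$ is $\mean{u}{S}$, the area of a panel $T$ is $|T|$, and $\delta_T$ is its surface measure. We write $\|\cdot\|_\omega$ for the norm of $L^2(\omega)$ and $(\cdot,\cdot)$ for the duality pairing that extends the inner product of $L^2(\Gamma)$. Constants $C,c>0$ may change from line to line and never depend on the mesh.

\section{Problem Setting and Known Results}\label{se:setting}

A mesh is a finite family of disjoint, relatively open panels $T\subset\Gamma$ whose closures cover $\Gamma$. Each panel has a flat model $T'$ of diameter $h_T$ and a collocation point $x_T\in T$. We set $h=\max_T h_T$ and consider three situations.
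\begin{itemize}
\item[(S)] $\Gamma$ is a compact $C^\infty$ surface without boundary, with unit normal $\nu$ and nearest-point projection $P$. Each $T'$ is a triangle with vertices on $\Gamma$ and angles of at least $30^\circ$. The panel is $T=P(T')$, and $x_T$ is the projection of the centroid of $T'$.
\item[(P)] $\Gamma$ is a planar Lipschitz polygon, that is, a screen. The panels are triangles with angles of at least $30^\circ$ or rectangles with aspect ratio at most $7/2$.
\item[(R)] $\Gamma$ is the boundary of a bounded Lipschitz polyhedron whose faces are parallel to the coordinate planes. The panels are rectangles with aspect ratio at most $3/2$.
\end{itemize}
In (P) and (R) we have $T'=T$, and $x_T$ is the centroid. Hanging nodes are allowed.

Let $\HH$ be $H^{-1/2}(\Gamma)$ for closed surfaces and $\widetilde H^{-1/2}(\Gamma)$ for screens. Its dual is $H^{1/2}(\Gamma)$, and continuous functions are dense in $\HH$. The \emph{potential} of $\rho\in\HH$ is the function on $\R^3$ defined by the integral in~\eqref{eq:bie} with $k=0$.

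\begin{lemma}[See~\cite{McL,SS,Ste}]\label{th:known}
(a) The potential $u$ of $\rho\in\HH$ solves $-\Delta u=\rho\,\delta_\Gamma$ in $\R^3$, and
\[
 \|\rho\|^2:=(V_0\rho,\rho)=\|\nabla u\|_{\R^3}^2
\]
defines an equivalent norm on $\HH$.

(b) The operator $K=V_k-V_0$ is compact from $\HH$ into $H^{1/2}(\Gamma)$ and bounded from $\HH$ into $C^{0,1}(\Gamma)$.

(c) The operator $V_k$ is bounded from $L^\infty(\Gamma)$ into $C^{0,3/4}(\Gamma)$.
\end{lemma}

For part (b), recall that the difference of the Helmholtz and Laplace potentials has its Laplacian in $H^1_{\rm loc}(\R^3)$. It therefore lies in $H^3_{\rm loc}(\R^3)\subset C^1(\R^3)$.

\begin{remark}[Assumption on injectivity]
We assume throughout that $V_k$ is injective, so that $V_k:\HH\to H^{1/2}(\Gamma)$ is an isomorphism. This holds for $k=0$ and for screens. For closed surfaces it excludes the interior Dirichlet eigenvalues.
\end{remark}

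Let $X_h$ be the space of functions $\chi$ that take a constant value $\chi_T$ on each panel. For continuous $f$, the collocation method is to find $\varphi_h\in X_h$ with
\begin{equation}\label{eq:coll}
 (V_k\varphi_h)(x_T)=f(x_T)\qquad\text{for all panels }T.
\end{equation}
We study it through the form
\begin{equation}\label{eq:form}
 a_h(\psi,\chi):=\sum_T|T|\,(V_k\psi)(x_T)\,\overline{\chi_T}=(V_k\psi,\chi)+E_h(V_k\psi,\chi),\qquad \psi,\chi\in X_h,
\end{equation}
where
\[
 E_h(w,\chi):=\sum_T|T|\,\big(w(x_T)-\mean{w}{T}\big)\,\overline{\chi_T}.
\]

\section{Periodization on a Single Panel}\label{se:panel}

In this section $T\subset\R^2\times\{0\}$ is a flat triangle or rectangle, $Z=T\times\R$ is the prism over $T$, and all functions are real. We define $\gamma(T)$ as the smallest constant $\gamma\ge0$ such that
\begin{equation}\label{eq:gamma}
 \phi\,|T|\,\big(\mean{u}{T}-u(x_T)\big)\le\gamma\,\|\nabla u\|_Z^2
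\end{equation}
for all $\phi\in\R$ and all $u$ with $\nabla u\in L^2(Z)$ and $-\Delta u=\phi\,\delta_T$ in $Z$. No condition is imposed on $\partial Z$, so that~\eqref{eq:gamma} holds whatever the neighbouring panels do. The number $\gamma(T)$ depends only on the shape of $T$. Our aim is to show that it is less than one.

We first apply periodization in a two-dimensional strip.

\begin{lemma}\label{th:strip}
Let $\Sigma=(x_0-L,x_0+L)\times\R$, let $I=(x_0-L,x_0+L)\times\{0\}$, and let $O\subset\overline\Sigma$ be the circle of radius $y>0$ around the origin. If $\nabla u\in L^2(\Sigma)$, then
\[
 |\mean{u}{O}-\mean{u}{I}|^2\le\mathcal E\,\|\nabla u\|_\Sigma^2,\qquad
 \mathcal E=\frac1{2\pi}\ln\frac{L}{\pi y\cos(\pi x_0/(2L))}+\frac{y}{\pi L}.
\]
\end{lemma}

\begin{proof}
Write points as $w=x+\ii z$. The $4L$-periodic Green's function of the Laplacian is
\[
 G(w)=-\frac1{2\pi}\ln\Big|2\sin\frac{\pi w}{4L}\Big|
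 =-\frac{|z|}{8L}+\frac1{2\pi}\sum_{j\ge1}\frac1j\,e^{-\pi j|z|/(2L)}\cos\frac{\pi jx}{2L}.
\]
By even reflection, $N(w,w')=G(w-w')+G(w+\overline{w'}-2x_0-2L)$ is a Neumann function of $\Sigma$. Let $m$ be the difference of the uniform probability measures on $O$ and $I$, and put $U=\int N(\cdot,w')\dd m(w')$. As $m$ has total mass zero, $\nabla U$ decays exponentially in $|z|$, and $\int_\Sigma\nabla U\cdot\nabla u=\int u\dd m$. The claimed inequality thus holds with the constant $\|\nabla U\|_\Sigma^2=\iint N\dd m\dd m$, which we now compute.

The segment $I$ and its mirror image fill one period. Hence only the zero mode of $G$ contributes to the mean of $N(w,\cdot)$ over $I$, which equals $-|z|/(4L)$. The part $I\times I$ of the double integral therefore vanishes. Since $\mean{|z|}{O}=2y/\pi$, the two mixed parts together give $y/(\pi L)$.

The function $N(w,w')+\frac1{2\pi}\ln|w-w'|$ is harmonic in each variable. Its mean over $O\times O$ is its value at $w=w'=0$, namely $\frac1{2\pi}\ln\big(L/(\pi\cos(\pi x_0/(2L)))\big)$. The mean of $\ln|w-w'|$ over $O\times O$ is $\ln y$. Adding these terms gives $\mathcal E$.
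\end{proof}

We use coordinates $(x,s,z)$ with the origin at $x_T$ and the $x$-axis parallel to a longest side of $T$. We scale such that this side lies on the line $s=-1$. A rectangle then becomes $(-\ell,\ell)\times(-1,1)$, where $\ell\ge1$ is its aspect ratio. After a reflection, a triangle becomes
\[
 T=\{-1<s<2,\ |x-\sigma s|<L(s)\},\qquad L(s)=\ell\,(1-s/2),\qquad \sigma\ge0,\qquad |T|=\tfrac92\ell .
\]
All its altitudes are at least $3$. In both cases the unit sphere $S$ lies in $\overline Z$.

For a triangle, the cotangents of the angles at the longest side are $c_\pm=\ell/2\pm\sigma>0$. The sides have the lengths $3\ell$ and $3(1+c_\pm^2)^{1/2}$, whence $c_+^2\le\ell^2-1$. If all angles are at least $30^\circ$, then also $c_+\le\sqrt3$. With $\vartheta=\sigma/\ell$ this gives $\ell\le2\sqrt3$ and
\begin{equation}\label{eq:theta}
 \big(\tfrac12+\vartheta\big)^2\le\min\{3/\ell^2,\,1-1/\ell^2\}\le\tfrac34 .
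\end{equation}

\begin{lemma}\label{th:sphere}
If $\nabla u\in L^2(Z)$, then $|T|\,|\mean{u}{S}-\mean{u}{T}|^2\le A\,\|\nabla u\|_Z^2$. Here, for a rectangle,
\begin{equation}\label{eq:Arect}
 A=\frac12+\frac\ell\pi\Big(1+\ln\frac{\ell}{2\pi}\Big),
\end{equation}
and for a triangle with angles of at least $30^\circ$,
\begin{equation}\label{eq:Atri}
 A=\big(A_1^{1/2}+0.24\big)^2,\qquad
 A_1=\frac{9\ell}{16\pi}\Big(2\ln\frac\ell\pi+\ln\frac{27}{16}+2\vartheta^2\Big)+\frac94\big(2-\sqrt3\big).
\end{equation}
\end{lemma}

\begin{proof}
By density we may take $u$ smooth. Let $v(s,z)$ be the mean of $u(\cdot,s,z)$ over the chord $|x-\sigma s|<L(s)$, where $\sigma=0$ and $L=\ell$ for a rectangle. The plane with fixed $s\in(-1,1)$ cuts $Z$ in a strip and $S$ in a circle of radius $y=(1-s^2)^{1/2}$. Moreover, $s$ is uniformly distributed on $S$. Lemma~\ref{th:strip} with $x_0=\sigma s$ and the Cauchy--Schwarz inequality give
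\begin{equation}\label{eq:slices}
 |T|\,\Big|\mean{u}{S}-\frac12\int_{-1}^1v(s,0)\dd s\Big|^2\le\frac{|T|}4\int_{-1}^1\mathcal E(s)\dd s\ \|\nabla u\|_Z^2 .
\end{equation}
For a rectangle, $\frac12\int_{-1}^1 v(s,0)\dd s=\mean{u}{T}$ and $|T|=4\ell$. Since $\int_{-1}^1\ln y\dd s=2\ln2-2$ and $\int_{-1}^1y\dd s=\pi/2$, we obtain~\eqref{eq:Arect}.

For a triangle we use in addition that
\[
 \int_{-1}^1\ln(1-s/2)\dd s=3\ln3-2\ln2-2,\qquad \int_{-1}^1\frac{y}{2-s}\dd s=\pi\big(2-\sqrt3\big).
\]
The cosine in $\mathcal E(s)$ is $\cos(\pi t/2)$ with $t=2\vartheta s/(2-s)$, and $|t|\le2\vartheta<3/4$ by~\eqref{eq:theta}. The function $-t^{-2}\ln\cos(\pi t/2)$ increases with $|t|$ and is less than $1.8$ at $t=3/4$. Hence
\[
 -\int_{-1}^1\ln\cos\frac{\pi t}2\dd s\le1.8\,\Big(\frac{56}3-16\ln3\Big)\vartheta^2\le2\vartheta^2 .
\]
The constant in~\eqref{eq:slices} is therefore at most $A_1$.

It remains to estimate
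\[
 R:=\frac12\int_{-1}^1v(s,0)\dd s-\mean{u}{T}=\int_{-1}^2D'(s)\,v(s,0)\dd s,\qquad
 D(s)=\begin{cases}(s+1)(2s-1)/18,&s\le1,\\ (2-s)^2/9,&s\ge1.\end{cases}
\]
The function $D$ is continuous and vanishes at $-1$ and $2$. Put $J_2=D(s)e^{-2|z|}$ and $J_3=\frac12D'(s)\sgn(z)e^{-2|z|}$. Then $\partial_sJ_2+\partial_zJ_3=D'(s)\delta(z)$, so that
\[
 R=-\iint(J_2\,\partial_sv+J_3\,\partial_zv)\dd s\dd z .
\]
Parametrize the chord by $x=\sigma s+\xi L(s)$, $|\xi|<1$. The last integrand is the mean over $\xi$ of $J\cdot\nabla u$, with $J=((\sigma-\xi\ell/2)J_2,\,J_2,\,J_3)$. The mean of $|J|^2$ is $\Lambda J_2^2+J_3^2$, where
\[
 \Lambda=1+\sigma^2+\frac{\ell^2}{12}=1+\frac{c_+^2-c_+c_-+c_-^2}{3}\le1+\frac{c_+^2}3\le2 .
\]
Direct integration gives
\[
 \int_{-1}^2\frac{D^2}{2-s}\dd s=\frac{81\ln3-87}{324}<\frac2{324},\qquad
 \int_{-1}^2\frac{(D')^2}{2-s}\dd s=\frac{81\ln3-72}{324}<\frac{17}{324}.
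\]
As the chord has length $\ell(2-s)$, the Cauchy--Schwarz inequality yields
\[
 |T|\,R^2\le\frac92\int_{-1}^2\frac{\Lambda D^2/2+(D')^2/8}{2-s}\dd s\ \|\nabla u\|_Z^2
 \le\frac92\cdot\frac{2+17/8}{324}\,\|\nabla u\|_Z^2\le0.24^2\,\|\nabla u\|_Z^2 .
\]
The triangle inequality now proves~\eqref{eq:Atri}.
\end{proof}

\begin{theorem}\label{th:panel}
We have $\gamma(T)\le0.97$ for all triangles with angles of at least $30^\circ$ and for all rectangles with aspect ratio at most $7/2$. For rectangles with aspect ratio at most $3/2$ we have $\gamma(T)\le0.3$.
\end{theorem}

\begin{remark}
The proof compares both $u(x_T)$ and $\mean{u}{T}$ with $\mean{u}{S}$. The first comparison is exact, and it produces a term of the favourable sign, caused by the panel's own charge. This term absorbs the error of the second comparison, which Lemma~\ref{th:sphere} controls. For triangles, a bubble function supplies the remaining margin.
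\end{remark}

\begin{proof}
By Lemma~\ref{th:sphere} and the Riesz theorem there is $F\in L^2(Z)^3$ with $|T|\,\|F\|_Z^2\le A$ and
\[
 \int_ZF\cdot\nabla w=\mean{w}{T}-\mean{w}{S}\qquad\text{whenever }\nabla w\in L^2(Z).
\]
Let $u$ and $\phi$ be as in~\eqref{eq:gamma}. Then $u+\phi|z|/2$ is harmonic in $Z$, and the mean value property gives $u(x_T)=\mean{u}{S}+\phi/4$.

Take $g\in H^1_0(Z)$ and put $p=\mean{g}{S}$, $q=\mean{g}{T}$ and $e=\|\nabla g\|_Z^2/|T|$. The equation for $u$ gives $\int_Z\nabla g\cdot\nabla u=\phi|T|q$. For $F_\tau=F+\tau\nabla g/|T|$ with $\tau q\ge0$ it follows that
\[
 \phi|T|\big(\mean{u}{T}-u(x_T)\big)=\phi|T|\int_ZF_\tau\cdot\nabla u-\frac{\phi^2|T|}4(1+4\tau q)
 \le\frac{|T|\,\|F_\tau\|_Z^2}{1+4\tau q}\,\|\nabla u\|_Z^2 .
\]
Since $\int_ZF\cdot\nabla g=q-p$, we arrive at
\begin{equation}\label{eq:ratio}
 \gamma(T)\le\frac{A+2\tau(q-p)+\tau^2e}{1+4\tau q}.
\end{equation}
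For rectangles we take $\tau=0$. The expression~\eqref{eq:Arect} increases for $\ell\ge1$. It is less than $0.294$ at $\ell=3/2$ and less than $0.963$ at $\ell=7/2$.

For a triangle with barycentric coordinates $\lambda_i$, we take $g=\beta\,(1-2|z|/3)_+$ with $\beta=27\lambda_1\lambda_2\lambda_3$. The numbers $1/|\nabla\lambda_i|$ are the altitudes, so that
\[
 \mu:=9\sum_i|\nabla\lambda_i|^2=\frac32+\frac2{\ell^2}+2\vartheta^2\le3 .
\]
The standard formula for integrals of barycentric monomials gives $\mean{\beta}{T}=9/20$, $\mean{\beta^2}{T}=81/280$ and $\mean{|\nabla\beta|^2}{T}=9\mu/20$. The mean of $\beta$ over the circle of radius $r$ around the centroid is $1-\mu r^2/4$. Consequently
\[
 q=\frac9{20},\qquad e=\frac{9\mu}{20}+\frac{27}{70},\qquad
 p=\int_0^1\Big(1-\frac{2z}3\Big)\Big(1-\frac\mu4(1-z^2)\Big)\dd z=\frac23-\frac\mu8 .
\]
In particular, the right-hand side of~\eqref{eq:ratio} increases with $A$ and $\mu$. We divide the range of $\ell$ into three intervals. On each of them we bound $\vartheta$ by~\eqref{eq:theta}, and then $A_1$ by inserting the right endpoint into~\eqref{eq:Atri}. Apart from the chosen value of $\tau$, the entries of the following table are upper bounds.
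\[
\begin{array}{c|ccccc|c}
 &2\vartheta^2&\mu&A_1&A&\tau&\gamma(T)\\\hline
 \ell\le5/2&0.268&3&0.753&1.23&2/5&0.96\\
 5/2\le\ell\le3&0.075&1.90&0.875&1.39&3/4&0.91\\
 3\le\ell\le2\sqrt3&0.012&1.74&1.057&1.61&3/4&0.97
\end{array}
\]
The last column proves the claim.
\end{proof}

\section{Discretization of the Integral Equation}\label{se:discrete}

We now transfer Theorem~\ref{th:panel} to the actual panels and sum over the mesh. Each panel is given a cell $\omega_T=\Psi_T(T'\times(-H,H))$, where $H$ depends only on $\Gamma$.

In case (S) we take $\Psi_T(x,z)=P(x)+z\nu(P(x))$, with $H$ smaller than the reach of $\Gamma$. The vertices of $T'$ lie on $\Gamma$ and its angles are bounded below. Hence $T'$ has distance $O(h_T^2)$ from $\Gamma$, and its normal differs from $\pm\nu$ by $O(h_T)$. It follows that $\nabla\Psi_T$ differs from a fixed orthogonal matrix by $O(h_T+|z|)$. In cases (P) and (R) the cell is the right prism over $T$. We take $H=\infty$ in case (P). In case (R), we take $2H$ smaller than the distance between any two distinct parallel planes that contain faces.

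In all cases $\omega_T\cap\Gamma=T$. No point lies in more than $M$ cells, where $M=1$ in (S) and (P). In (R) we have $M=3$, since the cells with a common normal direction are disjoint. We put $\gamma_0=0.97$ in (S) and (P), and $\gamma_0=0.3$ in (R). Finally, $B_T$ is the ball around $x_T$ whose radius is half the distance from the centroid of $T'$ to $\partial T'$, and $D_T=B_T\cap\Gamma$.

\begin{lemma}\label{th:local}
There is $h_0>0$ such that the following holds for $h\le h_0$, for every panel $T$, and for every $\rho\in\HH$ with potential $u$.

(a) We have $\|u-\mean{u}{T}\|_T\le Ch_T^{1/2}\|\nabla u\|_{\omega_T}$. If $\rho\in L^4(D_T)$, then
\[
 |u(x_T)-\mean{u}{T}|\le Ch_T^{-1/2}\|\nabla u\|_{\omega_T}+Ch_T^{1/2}\|\rho\|_{L^4(D_T)} .
\]

(b) If $\rho$ equals a constant $\phi$ on $T$, then $h_T^3|\phi|^2\le C\|\nabla u\|_{\omega_T}^2$.

(c) If moreover $\rho$ is real, then $\phi|T|\big(\mean{u}{T}-u(x_T)\big)\le(\gamma_0+0.01)\,\|\nabla u\|_{\omega_T}^2$.
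\end{lemma}

\begin{proof}
(a) For small $h$, the set $\Psi_T(T'\times(-h_T,h_T))$ contains $B_T$. After scaling, it is a uniformly bi-Lipschitz image of one of two fixed prisms. The trace and Poincar\'e inequalities give the first estimate, and they bound $|\mean{u}{\partial B_T}-\mean{u}{T}|$ by $Ch_T^{-1/2}\|\nabla u\|_{\omega_T}$. If $r$ is the radius of $B_T$, Green's formula reads
\begin{equation}\label{eq:green}
 u(x_T)=\mean{u}{\partial B_T}+\frac1{4\pi}\int_{D_T}\Big(\frac1{|y-x_T|}-\frac1r\Big)\rho(y)\dd s(y).
\end{equation}
By H\"older's inequality, the integral is at most $Ch_T^{1/2}\|\rho\|_{L^4(D_T)}$ in modulus.

(b) Test $-\Delta u=\phi\,\delta_T$ with a nonnegative bump function on $B_T$ of height one. Its integral over $T$ is at least $ch_T^2$, and its Dirichlet integral is at most $Ch_T$.

(c) Otherwise the inequality fails for a sequence of panels $T_n$ with $h_{T_n}\to0$, constants $\phi_n$ and functions $u_n$. The inequality is invariant under similarities, under adding constants to $u_n$, and under multiplying $(u_n,\phi_n)$ by a real number. We may thus assume that $T_n'$ has diameter one, that $x_{T_n}=0$, that $\mean{u_n}{T_n}=0$, and that $\|\nabla u_n\|_{\omega_{T_n}}=1$.

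The admissible shapes form a compact set, and $\phi_n$ is bounded by (b). After rotations, and along a subsequence, $\phi_n\to\phi$ and $T_n'$ converges to an admissible flat panel $T$ with centroid $0$. Compose the rescaled maps $\Psi_{T_n}$ with the affine maps from $T$ onto $T_n'$. The resulting maps are defined on sets that exhaust $Z=T\times\R$, and they tend to the identity in $C^1$ on bounded sets. A subsequence of the pulled-back functions converges weakly in $H^1$ on bounded parts of $Z$. The limit $u$ satisfies $\|\nabla u\|_Z\le1$, $\mean{u}{T}=0$ and $-\Delta u=\phi\,\delta_T$ in $Z$.

The functions $u_n$ themselves converge weakly to $u$ in $H^1$ on compact subsets of $Z$. Hence both terms on the right of~\eqref{eq:green} converge, and $u_n(0)\to u(0)$. In the limit we obtain $\phi|T|(\mean{u}{T}-u(0))\ge\gamma_0+0.01$, which contradicts Theorem~\ref{th:panel}.
\end{proof}

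For $\chi\in X_h$ and $\rho\in\HH$ we set
\[
 |\chi|_h^2=\sum_Th_T^3|\chi_T|^2,\qquad \osc_h(\rho)^2=\sum_Th_T^2\,\|\rho\|_{L^4(D_T)}^2 .
\]
Part (b) of the lemma gives the inverse estimate
\begin{equation}\label{eq:inverse}
 \osc_h(\chi)\le C|\chi|_h\le C\|\chi\|,\qquad\chi\in X_h .
\end{equation}
The Cauchy--Schwarz inequality gives $|E_h(w,\chi)|^2\le C|\chi|_h^2\sum_Th_T|w(x_T)-\mean{w}{T}|^2$. Since $\sum_Th_T^2\le C$, this implies
\begin{equation}\label{eq:E1}
 |E_h(w,\chi)|\le Ch^{1/4}\|w\|_{C^{0,3/4}(\Gamma)}\,|\chi|_h .
\end{equation}
Applying Lemma~\ref{th:local}(a) to $V_0\rho$ and~\eqref{eq:E1} to $K\rho$, we further obtain
\begin{equation}\label{eq:E2}
 |E_h(V_k\rho,\chi)|\le C\big(\|\rho\|+\osc_h(\rho)\big)\,|\chi|_h .
\end{equation}

\begin{theorem}\label{th:garding}
In each of the cases (S), (P) and (R) there is $h_0>0$ such that
\[
 \operatorname{Re}a_h(\chi,\chi)\ge\tfrac1{100}\|\chi\|^2+\operatorname{Re}(K\chi,\chi),\qquad\chi\in X_h,\quad h\le h_0 .
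\]
\end{theorem}

\begin{proof}
Let first $k=0$, and let $\chi$ be real with potential $u$. By~\eqref{eq:form} and Lemmas~\ref{th:known}(a) and~\ref{th:local}(c),
\[
 a_h(\chi,\chi)\ge\|\nabla u\|_{\R^3}^2-(\gamma_0+0.01)\sum_T\|\nabla u\|_{\omega_T}^2
 \ge\big(1-M(\gamma_0+0.01)\big)\|\chi\|^2\ge\tfrac1{50}\|\chi\|^2 .
\]
For complex $\chi$, we apply this to the real and imaginary parts. For $k>0$ the form contains the further terms $(K\chi,\chi)+E_h(K\chi,\chi)$. The second one is $O(h^{1/4})\|\chi\|^2$ by~\eqref{eq:E1}, \eqref{eq:inverse} and Lemma~\ref{th:known}(b).
\end{proof}

\begin{theorem}\label{th:conv}
In each of the cases (S), (P) and (R) there are $h_0,c,C>0$, depending only on $\Gamma$ and $k$, such that the following holds for all meshes with $h\le h_0$.

(a) The system~\eqref{eq:coll} is uniquely solvable, and
\begin{equation}\label{eq:infsup}
 \sup_{0\ne\chi\in X_h}\frac{|a_h(\psi,\chi)|}{\|\chi\|}\ge c\,\|\psi\|,\qquad\psi\in X_h .
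\end{equation}

(b) If $f$ is Lipschitz continuous and $V_k\varphi=f$, then $\|\varphi-\varphi_h\|\to0$ along every sequence of meshes with $h\to0$.

(c) If $f=V_k\varphi$ is continuous and $\varphi\in L^4(D_T)$ for all $T$, then
\[
 \|\varphi-\varphi_h\|\le C\inf_{\psi\in X_h}\big(\|\varphi-\psi\|+\osc_h(\varphi-\psi)\big).
\]
In particular, if $\varphi\in H^1(T)$ for all $T$, then
\[
 \|\varphi-\varphi_h\|\le C\Big(\sum_Th_T^3\,\|\nabla_\Gamma\varphi\|_T^2\Big)^{1/2}.
\]
\end{theorem}

\begin{proof}
(a) If~\eqref{eq:infsup} fails, there are meshes with $h\to0$ and $\psi_h\in X_h$ with $\|\psi_h\|=1$ for which the supremum tends to zero. We may assume that $\psi_h$ converges weakly to some $\psi\in\HH$. Let $\chi$ be continuous, and let $\chi_h\in X_h$ consist of its panel means. Then $\chi_h\to\chi$ in $\HH$ and $|\chi_h|_h\to0$. By~\eqref{eq:inverse} and~\eqref{eq:E2} we have $E_h(V_k\psi_h,\chi_h)\to0$, so that~\eqref{eq:form} yields $(V_k\psi,\chi)=0$. By density and injectivity, $\psi=0$. As $K$ is compact, $(K\psi_h,\psi_h)\to0$. Since also $a_h(\psi_h,\psi_h)\to0$, this contradicts Theorem~\ref{th:garding}. Unique solvability follows because the system is square.

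(b) For $\psi\in X_h$ put $w=f-V_k\psi=V_k(\varphi-\psi)$. By~\eqref{eq:coll} we have $a_h(\varphi_h-\psi,\chi)=(w,\chi)+E_h(w,\chi)$. Hence~\eqref{eq:infsup} implies
\begin{equation}\label{eq:strang}
 \|\varphi-\varphi_h\|\le C\|\varphi-\psi\|+C\sup_{0\ne\chi\in X_h}\frac{|E_h(w,\chi)|}{\|\chi\|}.
\end{equation}
Let $\psi$ consist of the panel means of a fixed continuous function $\psi^*$. Then $w$ stays bounded in $C^{0,3/4}(\Gamma)$ by Lemma~\ref{th:known}(c), and the supremum tends to zero by~\eqref{eq:E1} and~\eqref{eq:inverse}. Thus $\limsup\|\varphi-\varphi_h\|\le C\|\varphi-\psi^*\|$, and the right-hand side can be made arbitrarily small.

(c) The first estimate follows from~\eqref{eq:strang}, \eqref{eq:E2} and~\eqref{eq:inverse}. For the second, let $\psi$ consist of the panel means of $\varphi$, and let $u$ be the potential of $\rho=\varphi-\psi$. By Lemma~\ref{th:local}(a),
\[
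 \|\rho\|^2=\sum_T\int_T\big(u-\mean{u}{T}\big)\overline\rho\dd s\le C\Big(\sum_Th_T\|\rho\|_T^2\Big)^{1/2}\|\rho\| .
\]
It remains to insert the Poincar\'e--Sobolev inequalities $\|\rho\|_T\le Ch_T\|\nabla_\Gamma\varphi\|_T$ and $\|\rho\|_{L^4(T)}\le Ch_T^{1/2}\|\nabla_\Gamma\varphi\|_T$.
\end{proof}

\begin{remark}
The rate $h^{3/2}$ in part (c) is that of the Galerkin method. In case (P) with $k=0$, the cells are exact prisms and no smallness of $h$ is needed: the collocation matrix is invertible on every admissible mesh.
\end{remark}

\section{An Example of Divergence}\label{se:example}

We finally show that the angle condition cannot be replaced by shape regularity. Once more we pass to a periodic problem, in which the single-layer operator is diagonal. The \emph{$n$-th uniform refinement} of a triangulation divides each triangle into $n^2$ congruent triangles similar to it. These refinements are shape regular and quasi-uniform.

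\begin{theorem}\label{th:div}
There is a triangle $T_*$ with the following property. Let $k=0$, and let $\Gamma$ be a planar polygon or the boundary of a Lipschitz polyhedron. Take the uniform refinements of any triangulation of $\Gamma$ that contains a triangle similar to $T_*$. Then either~\eqref{eq:coll} is singular for infinitely many $n$, or there is a Lipschitz function $f$ for which the solutions $\varphi_h$ are unbounded in $\HH$.
\end{theorem}

\begin{proof}
The lines $y_1\in\Z$, $y_2\in\Z$ and $y_1+y_2\in\Z$ triangulate the plane, with centroids $\pm(\frac13,\frac13)+\Z^2$. The checkerboard
\[
 b(y)=\sgn(\sin\pi y_1\sin\pi y_2)=-\frac4{\pi^2}\sum_j\frac{e^{\ii\pi j\cdot y}}{j_1j_2}
\]
is constant on each triangle. Here and below, $j$ runs through the pairs of odd integers. We map this mesh by a matrix $B$ with $\det B>0$ and put $\xi_j=\pi B^{-\top}j$. On a plane, $V_0$ is the Fourier multiplier $1/(2|\xi|)$. This leads us to consider
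\[
 U_B(y)=-\frac2{\pi^2}\sum_j\frac{e^{\ii\pi j\cdot y}}{j_1j_2|\xi_j|}.
\]
The series converges absolutely, because $|j|\ge|j_1j_2|^{1/2}$. The function $U_B$ is even and changes its sign under a unit shift of $y_1$ or $y_2$. It therefore vanishes at all centroids if
\[
 Q(B):=\sum_j\frac{\cos(\pi(j_1+j_2)/3)}{j_1j_2\,|B^{-\top}j|}=0 .
\]
The function $Q$ is continuous. For coprime odd integers $m_1,m_2$ and $t>0$, choose $B$ such that $|B^{-\top}j|^2=|j|^2+t(m_2j_1-m_1j_2)^2$. As $t\to\infty$, only the odd multiples of $m=(m_1,m_2)$ survive, and dominated convergence gives
\[
 Q(B)\to\frac2{m_1m_2|m|}\sum_{l=1,3,5,\dots}\frac{\cos(\pi l(m_1+m_2)/3)}{l^3}.
\]
For $m=(1,-1)$ this limit is negative. For $m=(3,-1)$ it is positive, since the series starts with $-\frac12$ and its other terms add up to less than $0.06$ in modulus. The matrices with positive determinant form a connected set, so $Q(B)=0$ for some $B$. We let $T_*$ be the image under $B$ of the triangle with vertices $(0,0)$, $(1,0)$, $(0,1)$.

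After a similarity transformation, $T_*$ is a triangle of the given triangulation. Fix a nonzero $\zeta\in C_c^\infty(T_*)$, put $\rho_n(x)=\zeta(x)\,b(nB^{-1}x)$, and let $\chi_n$ consist of the panel means of $\rho_n$ on the $n$-th refinement. We claim that
\begin{equation}\label{eq:quasi}
 \max_T|(V_0\chi_n)(x_T)|\le Cn^{-2}\ln n,\qquad n\ge2 .
\end{equation}
The Fourier transform $\hat\zeta$ decays rapidly, and $\big||a+\eta|^{-1}-|a|^{-1}\big|\le|\eta|/(|a|\,|a+\eta|)$. In the plane of $T_*$ we therefore have, uniformly in $x$,
\[
 V_0\big(\zeta e^{\ii a\cdot x}\big)=\frac{\zeta e^{\ii a\cdot x}}{2|a|}+O(|a|^{-2})\qquad\text{for }|a|\ge\min_j|\xi_j| .
\]
The square partial sums of the series for $b$ converge in $L^4_{\rm loc}$, so we may apply $V_0$ term by term, with $a=n\xi_j$. This gives
\[
 (V_0\rho_n)(x)=n^{-1}\zeta(x)\,U_B(nB^{-1}x)+O(n^{-2}),\qquad x\in T_* ,
\]
and the first term vanishes at the centroids. The set $\Gamma\setminus T_*$ has positive distance from the support of $\zeta$. There, two integrations by parts in each term of the series give $V_0\rho_n=O(n^{-2})$.

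The difference $\rho_n-\chi_n$ is $O(1/n)$ and has mean zero on each panel. A panel $T$ hence contributes at most $Cn^{-4}(n^{-1}+|x-x_T|)^{-2}$ to its potential at $x$. Summing over $T$ proves~\eqref{eq:quasi}.

Distinct centroids have distance at least $c/n$. By~\eqref{eq:quasi}, the values $(V_0\chi_n)(x_T)$ extend to a function $f_n$ with $\|f_n\|_{C^{0,1}(\Gamma)}\le Cn^{-1}\ln n$, and $\chi_n$ solves~\eqref{eq:coll} for $f=f_n$. Testing with bump functions on disjoint balls, as in Lemma~\ref{th:local}(b), gives $\|\chi_n\|^2\ge c|\chi_n|_h^2\ge c/n$ for large $n$.

Suppose that~\eqref{eq:coll} is uniquely solvable for all large $n$. Then the solution operators from $C^{0,1}(\Gamma)$ into $\HH$ have norm at least $c\,n^{1/2}/\ln n$. The uniform boundedness principle provides the required function $f$.
\end{proof}

\end{document}
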